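\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,paralist}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{main}[theorem]{Main Result}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\HS}{\mathcal{D}_{5,5}}

\begin{document}

\title{Hartshorne's conjecture for varieties defined by quadrics over fields of arbitrary characteristic}
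\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hartshorne's conjecture on complete intersections for varieties defined by quadrics, in every characteristic and with smoothness relaxed to being a local complete intersection. Such a variety, of dimension $n$ and codimension $c$, is a complete intersection if $n>2c$. If $n=2c$, the only exceptions are the line Grassmannian in $\PP^9$ and the half-spin variety in $\PP^{15}$. For smooth complex varieties this is a theorem of Ionescu and Russo. We deduce that a prime ideal of height $c$ generated by quadrics is a complete intersection if it is one locally in height at most $3c+1$, and that this bound is sharp.
\end{abstract}

\section{Introduction}

A variety defined by quadrics is a point-line geometry as well as an algebraic variety: its intersection with a tangent space is the union of the lines through the point of contact. In small codimension these lines are so plentiful that they determine the variety. Over the complex numbers, this is usually exploited at a general point. We give an argument that works at every smooth point, and therefore in every characteristic.

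\subsection{Context: Complete intersections in small codimension}

Let $X\subseteq\PP^{N}$ be a smooth variety of dimension $n$ and codimension $c$. Hartshorne (\cite{Har}) conjectured that $X$ is a complete intersection if $n>2c$. The inequality cannot be relaxed, in view of the line Grassmannian $\Gr(2,5)\subseteq\PP^9$, for which $(n,c)=(6,3)$, and the half-spin variety $\HS\subseteq \PP^{15}$, for which $(n,c)=(10,5)$. Both are defined by quadrics. The conjecture is open in general, and much of what is known depends on information about the equations of $X$.

\begin{compactitem}
\item[$-$] Faltings (\cite{Fal}) showed that $X$ is a complete intersection if at most $N/2$ equations define it as a scheme.
\item[$-$] Over $\mathbb{C}$, Bertram, Ein and Lazarsfeld (\cite{BEL}) reached the same conclusion for any number of equations of degree at most $N/2c$. For quadrics, this reads $n\geq 3c$. Landsberg (\cite{Lan}) obtained a bound of the same order for singular complex varieties defined by quadrics.
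\item[$-$] Over any field, Erman, Sam and Snowden (\cite{ESS}) proved that $X$ is a complete intersection if $N$ is sufficiently large in terms of $c$ and the degree of $X$.
\item[$-$] Ionescu and Russo (\cite{IR}) proved the conjecture, with its exact bound, for smooth \emph{complex} varieties defined by quadrics. They also showed that, among those, the two varieties above are the only exceptions with $n=2c$.
\end{compactitem}

\subsection{Motivation: Positive characteristic and singular varieties}

The proof in \cite{IR} applies Faltings' criterion to the variety of lines through a general point of $X$. It needs that variety to be smooth. This follows from generic smoothness if $X$ is smooth and the characteristic is zero, but the deduction is not available if either hypothesis is dropped. The two exceptional varieties, on the other hand, exist over every field, and so do their incidence-geometric characterisations (\cite{SVM}). This leads to the following question.

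\textit{Does Hartshorne's conjecture hold for varieties defined by quadrics in positive characteristic, and do new exceptions appear when $n=2c$?}

To our knowledge, neither part has been answered before. The same goes for the analogous question on singular local complete intersections, even over $\mathbb{C}$.

\subsection{Main result: The conjecture and its extremal cases}

The precise statement is Main Result~\ref{main}. Leaving the conventions for later, it says the following.

\textbf{Main Result--informal statement.} \textit{Over an algebraically closed field of any characteristic, a locally complete intersection variety defined by quadrics and satisfying $n\geq 2c$ is a complete intersection, the line Grassmannian $\Gr(2,5)$ or the half-spin variety $\HS$.}

Like Ionescu and Russo, we study the scheme of lines through a point, which we call its \emph{residue}. We allow it to be singular, reducible and non-reduced. To each line we attach a space of hyperplanes that are tangent to $X$ all along that line. These spaces form a vector bundle on the residue, and its rank $a$ is positive unless $X$ is a complete intersection. Zak's theorem on tangencies (\cite{Zak}) bounds $a$ from above. A computation with Chern classes, of the kind used by Tango (\cite{Tan}) and Faltings (\cite{Fal}), bounds it from below. Together they give
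\[n-c-1\;\leq\; 2a\;\leq\; 3c-n-1,\]
and hence $n\leq 2c$. For smooth complex varieties, the case of equality belongs to Ein's classification of varieties with small duals (\cite{Ein}). In our setting, we determine the residues directly, and then recover $X$ from a characterisation over arbitrary fields due to Schillewaert and Van Maldeghem (\cite{SVM}).

\subsection{Structure of the paper}

\textbf{Section~\ref{QV}} contains the definitions, the examples and the formal statement of the main result. \textbf{Section~\ref{prel}} collects some standard tools. The proof occupies \textbf{Sections~\ref{res} to~\ref{glob}} and is outlined in \textbf{Section~\ref{sotp}}.

\section{Quadratic varieties}\label{QV}

Throughout, $\K$ is an algebraically closed field of arbitrary characteristic, $V$ is a vector space of dimension $N+1$ over $\K$, and $\PP^N=\PP(V)$. A \emph{variety} is an integral closed subscheme of a projective space. Points are closed points, and we use the same letter for a point and for a vector representing it.

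\subsection{Definition}

Let $X\subseteq\PP^N$ be a variety with ideal sheaf $\cI_X$, and let $I$ be the vector space of quadratic forms vanishing on $X$.

\begin{defi}
The variety $X$ is \emph{quadratic} if $I$ generates $\cI_X(2)$, that is, if $X$ is an intersection of quadrics as a scheme. It is \emph{lci} if it is a local complete intersection.
\end{defi}

Suppose that $X$ is quadratic. For $q\in I$, put $b_q(u,w)=q(u+w)-q(u)-q(w)$. For $x\in X$, put
\[C_x:=\{b_q(x,\cdot)\mid q\in I\}\subseteq V^*.\]
The common zeros of $C_x$ form the embedded Zariski tangent space $T_x\subseteq \PP^N$. Two points of $X$ are \emph{collinear} if they coincide or if the line joining them lies in $X$. We write $x^\perp$ for the set of points collinear to $x$. Since $q(sx+ty)=st\,b_q(x,y)$ for all $x,y\in X$ and $q\in I$, we have
\[x^\perp=X\cap T_x.\]

A smooth quadric of even dimension is called \emph{hyperbolic}, and its maximal linear subspaces are its \emph{generators}. Its bilinear form is non-degenerate, also in characteristic $2$. A hyperbolic quadric of dimension $0$ is a pair of points.

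\subsection{Three examples}

Let $\mathcal{R}_1$ be the Segre variety $\PP^1\times\PP^2\subseteq\PP^5$, and let $\mathcal{R}_2$ be the line Grassmannian $\Gr(2,5)\subseteq\PP^9$. The half-spin variety $\HS\subseteq\PP^{15}$ parametrises one family of generators of a hyperbolic quadric in $\PP^9$. All three are smooth and quadratic, and none is a complete intersection. The first two will occur as residues, and we record their elementary properties.

\begin{fact}\label{models}
Let $a\in\{1,2\}$. The variety $\mathcal{R}_a\subseteq\PP^{4a+1}$ has dimension $3a$, and none of its points is collinear to all others. Moreover:
\begin{compactenum}[$(i)$]
\item The singular locus of any quadric hypersurface containing $\mathcal{R}_a$ is a linear subspace contained in $\mathcal{R}_a$.
\item If $v,w\in\mathcal{R}_a$ are not collinear, then their tangent spaces span $\PP^{4a+1}$. The points collinear to both form a hyperbolic quadric of dimension $2a-2$. Together with $v$ and $w$, they span a subspace that meets $\mathcal{R}_a$ in a hyperbolic quadric $\xi(v,w)$ of dimension $2a$.
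\item Each point of $\mathcal{R}_a\setminus\xi(v,w)$ is collinear to all points of some generator of $\xi(v,w)$.
\end{compactenum}
\end{fact}

Indeed, after a change of basis, the quadric in $(i)$ is given by a single $2\times2$ minor or a single $4\times 4$ Pfaffian. The quadrics $\xi(v,w)$ are the grids $\PP^1\times\PP^1\subseteq\mathcal{R}_1$ and the Klein quadrics $\Gr(2,4)\subseteq\mathcal{R}_2$.

\subsection{Mazzocca--Melone sets}

Let $d\geq2$ be even, let $X$ be a spanning set of points of $\PP^N$, and let $\Xi$ be a family of at least two subspaces of dimension $d+1$. Suppose that each member of $\Xi$ meets $X$ in a hyperbolic quadric of dimension $d$. Then $(X,\Xi)$ is a \emph{Mazzocca--Melone set of split type $d$} if the following hold.
\begin{compactenum}
\item[(MM1)] Any two points of $X$ lie in a common member of $\Xi$.
\item[(MM2)] The intersection of two distinct members of $\Xi$ is contained in $X$.
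\item[(MM3)] For each $x\in X$, the tangent spaces at $x$ to the quadrics $X\cap W$, with $x\in W\in\Xi$, span a subspace of dimension at most $2d$.
\end{compactenum}

These sets have been classified over all fields. We need two cases of the classification.

\begin{fact}[{\cite[Main Result]{SVM}}]\label{MM}
A Mazzocca--Melone set of split type $4$ is projectively equivalent to $\Gr(2,5)\subseteq\PP^9$ or to $\Gr(2,6)\subseteq\PP^{14}$. One of split type $6$ is projectively equivalent to $\HS\subseteq\PP^{15}$.
\end{fact}

\subsection{Main result}

\begin{main}\label{main}
Let $\K$ be an algebraically closed field, and let $X$ be a quadratic variety of dimension $n$ and codimension $c$ which spans $\PP^N$.
\begin{compactenum}[$(i)$]
\item Suppose that $X$ is lci and $n\geq 2c$. Then either $X$ is the complete intersection of $c$ quadrics, or $n=2c$ and $X$ is projectively equivalent to $\Gr(2,5)\subseteq\PP^9$ or to $\HS\subseteq\PP^{15}$.
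\item In general, let $\sigma$ be the dimension of the locus where $X$ is not lci, with $\sigma=-1$ if this locus is empty. If $n\geq 2c+\sigma+2$, then $X$ is the complete intersection of $c$ quadrics.
\end{compactenum}
\end{main}

\begin{cor}\label{alg}
Let $\mathfrak{p}$ be a prime ideal of height $c$ in $S=\K[x_0,\dots,x_N]$, generated by quadratic forms. Suppose that $\mathfrak{p}S_{\mathfrak q}$ is generated by $c$ elements for every prime $\mathfrak{q}\supseteq\mathfrak{p}$ of height at most $3c+1$. Then $\mathfrak{p}$ is generated by $c$ elements.
\end{cor}

\begin{rem}
Both bounds are sharp. A cone over $\Gr(2,5)$ or $\HS$ with a vertex of dimension $\sigma$ is lci exactly outside its vertex, and has $n=2c+\sigma+1$. The ideals of $\Gr(2,5)$ and $\HS$ involve $3c+1$ variables, and are complete intersections at all primes of height at most $3c$ containing them.
\end{rem}

\subsection{Structure of the proof}\label{sotp}

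Part $(ii)$ and the corollary follow quickly from part $(i)$, so we concentrate on the latter.

In \textbf{Section~\ref{res}} we attach an integer $a\geq0$ to each smooth point of $X$. If $a=0$, then $X$ is a complete intersection (Proposition~\ref{a0}). If $a>0$, then $n=2c$ and $c=2a+1$ (Theorem~\ref{bound}). This already settles the case $n>2c$.

In \textbf{Section~\ref{extr}} we show that in the remaining case $a\leq2$, and that the residue of every smooth point is $\mathcal{R}_a$ (Theorem~\ref{residues}).

In \textbf{Section~\ref{glob}} we pass from the residues to $X$ itself. We prove that $X$ is smooth and is a Mazzocca--Melone set of split type $2a+2$ (Theorem~\ref{isMM}), after which Fact~\ref{MM} identifies it.

\section{Preliminaries}\label{prel}

The results in this section are known. We include the short proofs in order to show that they require neither smoothness nor characteristic zero.

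\subsection{Degrees and cohomology}

\begin{lemma}\label{degree}
Let $Y\subseteq\PP^m$ be a subscheme of pure codimension $e$ defined by quadrics. Then $\deg Y\leq 2^e$, and if equality holds, $Y$ is the complete intersection of $e$ quadrics.
\end{lemma}

\begin{proof}
As $\K$ is infinite, $e$ general quadrics containing $Y$ define a complete intersection $Y'\supseteq Y$ of degree $2^e$. If $\deg Y=2^e$, then $Y$ and $Y'$ agree at every generic point of $Y'$. Since $Y'$ has no embedded components, $Y=Y'$.
\end{proof}

We use the self-intersection formula (\cite[Corollary~6.3]{Ful}) in the following form.

\begin{fact}\label{self}
Let $Y\subseteq\PP^m$ be an lci subscheme of pure codimension $e$, with normal bundle $\cN_Y$, and let $Z\subseteq Y$ be a variety of dimension $e$. Then
\[\deg\big(c_e(\cN_Y)\cap[Z]\big)=\deg Y\cdot\deg Z.\]
\end{fact}

Fix a prime $l$ different from the characteristic. We write $H^i$ for \'etale cohomology with coefficients in $\mathbb{Q}_l$, omitting Tate twists, and $h$ for the hyperplane class. On a projective scheme $Y$, we have $h^j\neq0$ for $0\leq j\leq\dim Y$.

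\begin{lemma}\label{lef}
Suppose that $Y\subseteq\PP^m$ is, as a set, the common zero locus of $e$ forms. Then the restriction $H^i(\PP^m)\to H^i(Y)$ is bijective for $i<m-e$.
\end{lemma}

\begin{proof}
The complement $U$ of $Y$ is covered by $e$ affine open sets, and their intersections are affine too. By Artin's vanishing theorem (\cite[VI.7.2]{Mil}) and the Mayer--Vietoris sequence, $H^i(U)=0$ for $i\geq m+e$. Since $U$ is smooth, Poincar\'e duality gives $H^i_c(U)=0$ for $i\leq m-e$. The assertion follows from the exact sequence $H_c^i(U)\to H^i(\PP^m)\to H^i(Y)\to H_c^{i+1}(U)$.
\end{proof}

\subsection{Tangent hyperplanes}

The next lemma is a case of Zak's theorem on tangencies (\cite[Chapter~I]{Zak}), with its usual proof. It relies on the connectedness theorem of Fulton and Hansen (\cite{FH}), which holds in every characteristic: if a morphism from an irreducible projective variety to $\PP^m\times\PP^m$ has an image of dimension greater than $m$, then the preimage of the diagonal is connected.

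\begin{lemma}\label{zak}
Let $X$ be a variety of codimension $c$ spanning $\PP^N$, and let $Y\subseteq X$ be a variety. If some hyperplane contains the embedded Zariski tangent space $T_y$ of $X$ for every $y\in Y$, then $\dim Y\leq c-1$.
\end{lemma}

\begin{proof}
Call the hyperplane $H$, and take $y_0\in Y$ and $x_0\in X\setminus H$. The line $x_0y_0$ is not contained in $T_{y_0}$, so it has a point $p\notin X$. As $p\neq y_0$, we also have $p\notin H$. Hence the projection $f\colon X\to\PP^{N-1}$ from $p$ is finite, and it is unramified at every point of $Y$.

Consider $D:=\{(y,x)\in Y\times X\mid f(y)=f(x)\}$. The diagonal of $Y$ is closed in $D$, and it is open because $f$ is unramified along $Y$. It does not contain $(y_0,x_0)\in D$, so $D$ is disconnected. By the connectedness theorem, $\dim Y+\dim X\leq N-1$.
\end{proof}

\section{Point residues and the bound $n\leq 2c$}\label{res}

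From now until Section~\ref{concl}, $X$ is a quadratic lci variety spanning $\PP^N$, with $n\geq 2c$. The cases $c\leq1$ being trivial, we assume that $c\geq2$.

Let $\cN^\vee:=\cI_X/\cI_X^2$ be the conormal bundle. Then $\cE:=\cN^\vee(2)$ is a vector bundle of rank $c$, generated by $I$. Differentiation gives a homomorphism
\[\partial\colon \cN^\vee(1)\to V^*\otimes\cO_X.\]
On the fibre at $y\in X$, it takes the class of $q\in I$ to $b_q(y,\cdot)$, so its image is $C_y$. If $y$ is a smooth point, it identifies the fibre with $C_y$.

We fix an arbitrary smooth point $x$ of $X$.

\subsection{The residue of a smooth point}

Let $P_x\cong\PP^{n-1}$ be the space of lines through $x$ in $T_x$. Each $q\in I$ induces a quadratic form $\bar q$ on $P_x$, because $q(x)=0$ and $b_q(x,\cdot)$ vanishes on $T_x$.

\begin{defi}
The \emph{residue} $R=R_x$ is the subscheme of $P_x$ defined by the forms $\bar q$ with $q\in I$. Its points $v$ correspond to the lines $L_v$ of $X$ through $x$.
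\end{defi}

Note that two points of $x^\perp\setminus\{x\}$ are collinear in $X$ if and only if their images are collinear in $R$.

\begin{lemma}\label{cquad}
The form $\bar q$ depends only on $H:=b_q(x,\cdot)\in C_x$. Consequently, $R$ is defined by $c$ quadratic forms, it is non-empty and connected, and $H^{2j}(R)$ is spanned by $h^j$ whenever $2j<n-c-1$.
\end{lemma}

\begin{proof}
Suppose that $b_q(x,\cdot)=0$. In affine coordinates centred at $x$, the polynomial $q$ is then homogeneous. As it vanishes on $X$, it vanishes on the tangent cone at $x$, which is $T_x$. So $\bar q=0$. The other assertions follow from $\dim C_x=c$, from $n-1-c\geq1$ and from Lemma~\ref{lef}.
\end{proof}

\textbf{Notation.} For $H\in C_x$, we denote the corresponding form $\bar q$ by $q_H$.

\begin{lemma}\label{split}
There is an integer $a=a(x)\geq 0$ such that $\cE|_{L_v}\cong\cO(1)^{a}\oplus\cO^{c-a}$ for all $v\in R$. Moreover, $\partial$ maps $H^0(L_v,\cN^\vee(1))$ isomorphically onto an $a$-dimensional subspace $A_v$ of $C_x$, and:
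\begin{compactenum}[$(i)$]
\item $A_v\subseteq C_y$ for every $y\in L_v$;
\item the spaces $A_v$ are the fibres of a subbundle $\cA$ of $C_x\otimes\cO_R$.
\end{compactenum}
\end{lemma}

\begin{proof}
Write $\cE|_{L_v}$ as a sum of line bundles. Since $\cE$ is generated by its sections, their degrees are at least $0$. Since $\partial$ is injective on the fibre at $x$, it embeds $\cE(-1)|_{L_v}$ as a subsheaf of a trivial bundle, so their degrees are at most $1$. The number $a$ is the degree of $\cE|_{L_v}$, and this is constant because $R$ is connected.

The image under $\partial$ of a section of $\cN^\vee(1)|_{L_v}$ is a constant element of $V^*$, and it belongs to $C_y$ for each $y\in L_v$. This gives $A_v$ and proves $(i)$.

Finally, $H^1(L_v,\cN^\vee(1))=0$ for all $v$. By cohomology and base change, applied to the family of lines over $R$, the spaces $H^0(L_v,\cN^\vee(1))$ form a vector bundle on $R$. Evaluation at $x$ is injective on each of them, and $(ii)$ follows.
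\end{proof}

We put $\cQ:=(C_x\otimes\cO_R)/\cA$, a bundle of rank $c-a$, and we let
\[g\colon R\to\Gr(a,C_x)\colon v\mapsto A_v\]
be the associated morphism. The pull-back of the Pl\"ucker class under $g$ is $c_1(\cQ)$.

The next lemma says that, near $v$, the equations coming from $A_v$ are redundant.

\begin{lemma}\label{local}
Let $v\in R$, let $B$ be the local ring of $P_x$ at $v$, with maximal ideal $\fm$, and let $J\subseteq\fm$ be the ideal of $R$. Then $q_H\in\fm J$ for every $H\in A_v$. Consequently:
\begin{compactenum}[$(i)$]
\item each irreducible component of $R$ has dimension at least $n-1-c+a$;
\item if all components have exactly this dimension, then $R$ is lci, and the map $H\mapsto q_H$ induces an isomorphism $\cQ(-2)|_Z\cong\cN_R^\vee|_Z$ for each variety $Z\subseteq R$.
\end{compactenum}
\end{lemma}

\begin{proof}
Put $B':=B/\fm J$ and $J':=J/\fm J$. The tautological family of lines over $B'$ is a morphism
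\[\varphi\colon\PP^1_{B'}\to\PP^N\colon (s:t)\mapsto sx+t\tilde v,\]
where $\tilde v$ is a vector with coordinates in $B'$ that represents the tautological point of $P_x$. For $q\in I$, we have $\varphi^*q=t^2\bar q$, where $\bar q$ is now read as an element of $J'$. As $I$ generates $\cI_X(2)$, it follows that $\varphi^*$ maps $\cI_X$ into $J'\otimes_\K\cO_{L_v}$. Since $\fm J'=0$, this map factors through $\cN^\vee|_{L_v}$. After twisting, we obtain a homomorphism of $\cO_{L_v}$-modules
\[\cE|_{L_v}\to J'\otimes_\K\cO_{L_v}(2)\colon q\mapsto \bar q\otimes t^2.\]
The sections $q$ generate the source, so we may divide by $t^2$. The result is a homomorphism from $\cE|_{L_v}$ to the trivial bundle $J'\otimes_\K\cO_{L_v}$, taking $q$ to the constant section $\bar q$. It must vanish on the subbundle $\cO(1)^a$, whose fibre at $x$ is $A_v$. Hence $q_H\in\fm J$ for $H\in A_v$.

Thus $C_x/A_v$ maps onto $J/\fm J$. By Nakayama's lemma, $J$ is generated by $c-a$ elements, which gives $(i)$. Under the hypothesis of $(ii)$, these elements form a regular sequence. The surjection $C_x\otimes\cO_R(-2)\to\cN_R^\vee$ is then a map onto a vector bundle of rank $c-a$, and its kernel has fibre $A_v$ at each point $v$. On the reduced scheme $Z$, this kernel therefore coincides with $\cA(-2)$.
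\end{proof}

\subsection{The case $a=0$}

\begin{prop}\label{a0}
If $a(x)=0$, then $X$ is the complete intersection of $c$ quadrics.
\end{prop}

\begin{proof}
The surjection $I\otimes\cO_X\to\cE$ defines a morphism from $X$ to a Grassmannian. This morphism contracts every line through $x$, since $\cE$ has degree $0$ on it. So it is constant on $x^\perp$. Now $\dim x^\perp=\dim R+1\geq n-c\geq c$, and hence we can choose a variety $Z\subseteq x^\perp$ of dimension $c$. Then $\cE|_Z$ is trivial, that is, $\cN|_Z\cong\cO(2)^c$. Fact~\ref{self} yields $\deg X=2^c$, and Lemma~\ref{degree} concludes the proof.
\end{proof}

\subsection{The case $a>0$}

For a non-zero $H\in C_x$, put $F_H:=\{v\in R\mid H\in A_v\}$. Let $\PP(\cA)$ be the bundle of one-dimensional subspaces of $\cA$. The closed sets $F_H$ are the fibres of the natural morphism $\PP(\cA)\to\PP(C_x)$.

\begin{lemma}\label{upper}
Suppose that $a>0$. Then $\dim F_H\leq c-2$ for every non-zero $H\in C_x$. Consequently:
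\begin{compactenum}[$(i)$]
\item $\dim R\leq 2c-2-a$ and $2a\leq 3c-n-1$;
\item $g$ is not constant on any irreducible component of $R$, and $c_1(\cQ)\neq0$ in $H^2(R)$.
\end{compactenum}
\end{lemma}

\begin{proof}
By Lemma~\ref{split}$(i)$, the form $H$ vanishes on $T_y$ for every point $y$ of the cone with vertex $x$ over $F_H$. Lemma~\ref{zak} gives $\dim F_H+1\leq c-1$.

It follows that $\dim R+a-1=\dim\PP(\cA)\leq(c-1)+(c-2)$. Together with Lemma~\ref{local}$(i)$, this proves $(i)$.

Each component of $R$ has dimension at least $n-1-c+a\geq c$, so it is not contained in any $F_H$. Hence $g$ is not constant on it. In particular, $c_1(\cQ)$ has positive degree on some curve.
\end{proof}

\begin{lemma}\label{lower}
If $a>0$, then $2a\geq n-c-1$.
\end{lemma}

\begin{proof}
Suppose that $2a<n-c-1$. By Lemma~\ref{cquad}, the total Chern class of $\cA$ equals $p(h)$, for a polynomial $p\in\mathbb{Q}_l[t]$ of degree at most $a$ with $p(0)=1$. Write $1/p=\sum_j r_jt^j$. Then $c_j(\cQ)=r_jh^j$ for all $j$.

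As $\cQ$ has rank $c-a$ and $\dim R\geq c$, we get $r_j=0$ for $c-a<j\leq c$. So the polynomial $r:=\sum_{j\leq c-a}r_jt^j$ satisfies $pr\equiv1\pmod{t^{c+1}}$. Since $pr$ has degree at most $c$, this means that $pr=1$. Hence $p=1$ and $c_1(\cQ)=0$, contradicting Lemma~\ref{upper}$(ii)$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{bound}
If $X$ is not the complete intersection of $c$ quadrics, then there is an integer $a\geq1$ such that
\[c=2a+1,\qquad n=4a+2,\qquad N=6a+3.\]
For each smooth point $x$, we have $a(x)=a$, and $R_x$ is an lci scheme of pure dimension $3a$ in $\PP^{4a+1}$.
\end{theorem}

\begin{proof}
Let $x$ be any smooth point. By Proposition~\ref{a0}, $a:=a(x)$ is positive. Lemmas~\ref{upper} and~\ref{lower} give $n-c-1\leq2a\leq3c-n-1$. As $n\geq2c$, we conclude that $n=2c$ and $2a=c-1$. In particular, $a$ does not depend on $x$.

The lower bound of Lemma~\ref{local}$(i)$ and the upper bound of Lemma~\ref{upper}$(i)$ are now both equal to $3a$, so Lemma~\ref{local}$(ii)$ applies.
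\end{proof}

\section{The residues in the extremal case}\label{extr}

We henceforth assume that $X$ is not the complete intersection of $c$ quadrics, so that Theorem~\ref{bound} applies. As before, $R$ is the residue of a smooth point $x$.

\subsection{The Segre variety}

\begin{lemma}\label{a1}
If $a=1$, then $R$ is projectively equivalent to $\mathcal{R}_1$.
\end{lemma}

\begin{proof}
Here $R\subseteq\PP^5$ has pure dimension $3$, and the fibres of $g\colon R\to\PP^2$ are the sets $F_H$, of dimension at most $1$.

We claim that no union $Y$ of components of $R$ is the zero set of two forms. Otherwise $H^2(Y)$ is spanned by $h$, by Lemma~\ref{lef}. Then $c_1(\cQ)|_Y$ is a multiple of $h$, so $g$ contracts either all curves of $Y$ or none. The first option is excluded by the dimension of the fibres, and the second by $\dim Y>2$. This shows the claim.

By the claim and Lemma~\ref{degree}, $\deg R\leq3$. The claim also shows that each component of $R$, with its reduced structure, spans $\PP^5$, and hence has degree at least $3$. So $R$ is irreducible and generically reduced, of degree $3$. Being lci, it is reduced.

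By the classification of varieties of minimal degree, which is valid in all characteristics (\cite{EH}), $R$ is either $\mathcal{R}_1$ or a cone over a twisted cubic or a cubic surface scroll. These cones are not lci at their vertices.
\end{proof}

\subsection{The line Grassmannian}

Suppose now that $a\geq2$. Since $n-c-1=2a$, Lemma~\ref{cquad} controls all Chern classes of $\cA$ except the last. We can therefore write
\[c(\cA)=p(h)+\eta,\qquad \eta:=c_a(\cA),\]
where $p\in\mathbb{Q}_l[t]$ has degree at most $a-1$ and $p(0)=1$. Again put $1/p=\sum_j r_jt^j$. Then
\begin{equation}\label{cQ}
c(\cQ)=p(h)^{-1}-\eta\, p(h)^{-2}+\eta^2p(h)^{-3}-\cdots.
\end{equation}
In particular $c_1(\cQ)=r_1h$, and $r_1\neq0$ by Lemma~\ref{upper}$(ii)$.

\begin{lemma}\label{Z}
There is a variety $Z\subseteq R$ of dimension $2a-1$ such that $c_j(\cQ)|_Z=r_jh^j$ for all $j$. For $j\leq2a-1$, the coefficient $r_j$ is a non-negative rational number, and it is zero if moreover $j\geq a+2$.
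\end{lemma}

\begin{proof}
We have $\dim\PP(\cA)=4a-1$ and $\dim\PP(C_x)=2a$. So some $F_H$ contains a variety $Z$ of dimension $2a-1$. On $Z$, the form $H$ is a nowhere vanishing section of $\cA$, and hence $\eta|_Z=0$. The first assertion follows from~\eqref{cQ}.

For $j\leq 2a-1$, the number $r_j\deg Z$ is thus the degree of $c_j(\cQ)h^{2a-1-j}\cap[Z]$. It is a non-negative integer because $\cQ$ is generated by its sections (\cite[Example~12.1.7]{Ful}). It vanishes if $j$ exceeds the rank $a+1$ of $\cQ$.
\end{proof}

\begin{lemma}\label{a3}
We have $a\leq2$.
\end{lemma}

\begin{proof}
Suppose that $a\geq3$. Then $a+2\leq 2a-1$, so $r_{a+2}=0$, and $\eta^2$ does not contribute to the part of~\eqref{cQ} of degree $a+2$. That part reads
\[0=c_{a+2}(\cQ)=-(r_1^2+2r_2)\,\eta h^2.\]
As $r_1>0$ and $r_2\geq0$, we obtain $\eta h^2=0$.

Multiplying~\eqref{cQ} by $h^2$ now gives $c_j(\cQ)h^2=r_jh^{j+2}$ for all $j$. Since $\dim R=3a\geq2a+2$, it follows that $r_j=0$ for $a+2\leq j\leq2a$. So $r:=\sum_{j\leq a+1}r_jt^j$ satisfies $pr\equiv1\pmod{t^{2a+1}}$. But $pr$ has degree at most $2a$. Hence $p=1$, contradicting $r_1\neq0$.
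\end{proof}

\begin{lemma}\label{a2}
If $a=2$, then $R$ is projectively equivalent to $\mathcal{R}_2$.
\end{lemma}

\begin{proof}
Here $R\subseteq\PP^9$ is lci of pure codimension $3$. We have $p=1-\lambda t$, where $\lambda=r_1$ is a positive rational number, and so $r_j=\lambda^j$. Let $Z$ be the threefold of Lemma~\ref{Z}. By Lemma~\ref{local}$(ii)$, $\cN_R|_Z\cong\cQ^\vee(2)|_Z$. Hence Fact~\ref{self} gives
\[\deg R=8-4\lambda+2\lambda^2-\lambda^3=(2-\lambda)(4+\lambda^2).\]
Thus $\lambda$ is a rational algebraic integer with $0<\lambda<2$. So $\lambda=1$ and $\deg R=5$.

The morphism $g\colon R\to\Gr(2,C_x)$ therefore pulls the Pl\"ucker class back to $h$. In particular it is finite, and each component of $R$ maps onto the six-dimensional variety $\Gr(2,C_x)$. The latter has degree $5$ as well. Comparing degrees, we see that $R$ is irreducible and generically reduced, and that $g$ has degree $1$. Being lci, $R$ is reduced. So $g$ is a finite birational morphism onto a smooth variety, and hence an isomorphism.

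The Picard group of $\Gr(2,5)$ is generated by the Pl\"ucker bundle, so $\cO_R(1)$ is that bundle. The inclusion $R\subseteq P_x$ is therefore the Pl\"ucker embedding followed by a linear map between vector spaces of dimension $10$. This map is injective: every element of $\bigwedge^2\K^5$ is a sum of at most two decomposable vectors, so a non-trivial kernel would produce a base point or identify two points. The lemma follows.
\end{proof}

Lemmas~\ref{a1}, \ref{a3} and~\ref{a2} combine into the following statement.

\begin{theorem}\label{residues}
We have $a\in\{1,2\}$, and the residue of each smooth point of $X$ is, as a scheme, projectively equivalent to $\mathcal{R}_a$.
\end{theorem}

\section{From the residues to the variety}\label{glob}

We keep the assumptions of Section~\ref{extr}. Dimensions of subspaces of $\PP^N$ are projective dimensions. For each smooth point $z$, the set $z^\perp$ is a cone over $\mathcal{R}_a$, and so it is irreducible of dimension $3a+1$.

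\subsection{Collinear points}

\begin{lemma}\label{coll}
Let $z$ be a smooth point of $X$, let $x\in z^\perp\setminus\{z\}$, and let $v\in R_z$ correspond to the line $zx$. Then $x$ is a smooth point of $X$. Moreover, $T_x\cap T_z$ is the cone with vertex $z$ over the tangent space of $R_z$ at $v$, and $C_x\cap C_z=A_v$.
\end{lemma}

\begin{proof}
Inside $T_z$, the subspace $T_x\cap T_z$ is defined by the forms $b_q(x,\cdot)$ with $q\in I$. On $P_z$, these are the differentials at $v$ of the equations of $R_z$. This gives the description of $T_x\cap T_z$. Since $R_z$ is smooth, $\dim(T_x\cap T_z)=3a+1$.

By Lemma~\ref{split}$(i)$, $A_v\subseteq C_x\cap C_z$, so $\dim\<T_x,T_z\>\leq N-a=5a+3$. Therefore
\[\dim T_x\leq(5a+3)+(3a+1)-(4a+2)=n.\]
Hence $x$ is a smooth point and equality holds throughout. In particular, $C_x\cap C_z=A_v$.
\end{proof}

\subsection{The quadric through two non-collinear points}

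\begin{lemma}\label{perp}
Let $x$ be a smooth point of $X$, and let $y\in X\setminus x^\perp$ be such that $Y:=x^\perp\cap y^\perp$ is non-empty. Then $M:=T_x\cap T_y$ has dimension $2a+1$, and $Y$ is a hyperbolic quadric of dimension $2a$ in $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{coll}, all points of $Y$ are smooth points of $X$, and hence so is $y$. Take any $z\in Y$. Let $v,w\in R_z$ correspond to the lines $zx$ and $zy$. They are not collinear in $R_z$.

\textit{Claim: $C_x\cap C_y=0$.} Suppose that $0\neq H\in C_x\cap C_y$. By Lemma~\ref{coll} and Fact~\ref{models}$(ii)$, the subspaces $T_x\cap T_z$ and $T_y\cap T_z$ span $T_z$. So $H\in C_z$, and Lemma~\ref{coll} gives $H\in A_v\cap A_w$. The form $q_H$ on $P_z$ is not zero, for otherwise Lemma~\ref{local}$(ii)$ would give $F_H=R_z$, contrary to Lemma~\ref{upper}. By Lemma~\ref{local}, the quadric $q_H=0$ is singular at $v$ and at $w$. Then $v$ and $w$ are collinear by Fact~\ref{models}$(i)$, a contradiction. This shows the claim.

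It follows that $\dim M=2n-N=2a+1$. Now $Y=X\cap M$ is the intersection of two subvarieties of dimension $3a+1$, and it lies in the smooth locus of $X$. So each component of $Y$ has dimension at least $2(3a+1)-n=2a$.

On the other hand, the lines of $Y$ through $z$ correspond to the points of $R_z$ collinear to both $v$ and $w$. By Fact~\ref{models}$(ii)$, they form a family of dimension $2a-2$. This holds for every $z\in Y$, so $Y$ contains no hyperplane of $M$ and is not a cone. As $Y$ is defined by quadrics, we conclude that it is an irreducible quadric hypersurface of $M$ without singular points.
\end{proof}

\begin{cor}\label{diam}
The variety $X$ is smooth, and $x^\perp\cap y^\perp\neq\emptyset$ for all $x,y\in X$.
\end{cor}

\begin{proof}
Fix a smooth point $x$ and consider the closed set
\[D:=\{(z,y)\in x^\perp\times X\mid y\in z^\perp\}.\]
All points of $x^\perp$ are smooth, so all fibres of $D\to x^\perp$ are irreducible of dimension $3a+1$. Hence $D$ is irreducible of dimension $6a+2$. By Fact~\ref{models}, it contains a pair $(z,y)$ with $y\notin x^\perp$. By Lemma~\ref{perp}, the fibre of the second projection over such a point $y$ has dimension $2a$. The image of this projection is therefore a closed set of dimension at least $4a+2=n$, and so it equals $X$.

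Thus every point of $X$ is collinear to a point of $x^\perp$, and is smooth by Lemma~\ref{coll}. Consequently, $x$ can be any point of $X$.
\end{proof}

For non-collinear points $x,y\in X$, we define
\[W(x,y):=\<x,\,y,\,T_x\cap T_y\>.\]

\begin{lemma}\label{symp}
The subspace $W:=W(x,y)$ has dimension $2a+3$, and $\Sigma:=X\cap W$ is a hyperbolic quadric of dimension $2a+2$. If $x',y'\in\Sigma$ are not collinear, then $x'^\perp\cap y'^\perp\subseteq\Sigma$ and $W(x',y')=W$.
\end{lemma}

\begin{proof}
Let $M$ and $Y$ be as in Lemma~\ref{perp}, and let $q_0$ be an equation of $Y$ in $M$. The forms $b_q(x,\cdot)$ and $b_q(y,\cdot)$ vanish on $M$ for all $q\in I$, whereas $b_q(x,y)\neq0$ for some $q$. So $x$ and $y$ are independent modulo $M$, and $\dim W=2a+3$. Moreover, there are linear forms $\alpha,\beta$ on $I$, with $\beta\neq0$, such that
\[q(sx+ty+m)=\beta(q)\,st+\alpha(q)\,q_0(m)\qquad(q\in I,\ m\in M).\]

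Take $z\in Y$, with $v,w\in R_z$ as before. By Fact~\ref{models}$(ii)$, the cone with vertex $z$ over $\xi(v,w)$ lies in $X\cap W$. It is irreducible and contains $x$ and $y$, so it has a point with $st\neq0$. All $q\in I$ vanish at this point. Hence $\beta=\kappa\alpha$ for some $\kappa\in\K$, and $\kappa\neq0$. So $\Sigma$ is the hyperbolic quadric $\kappa st+q_0(m)=0$.

Finally, the points of $\Sigma$ collinear to $x'$ and $y'$ form a quadric of dimension $2a$. By Lemma~\ref{perp}, this is all of $x'^\perp\cap y'^\perp$, and it spans $T_{x'}\cap T_{y'}$. Therefore $W(x',y')=W$.
\end{proof}

Let $\Xi$ be the family of all subspaces $W(x,y)$.

\begin{lemma}\label{ptsymp}
If $W\in\Xi$ and $x\in X\setminus W$, then $T_x\cap W\subseteq X$.
\end{lemma}

\begin{proof}
Put $\Sigma:=X\cap W$. The subspace $T_x\cap W$ has dimension at least $(4a+2)+(2a+3)-(6a+3)=2$, so it contains a point $z$ of $\Sigma$. This point is collinear to $x$.

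The lines of $\Sigma$ through $z$ form a hyperbolic quadric of dimension $2a$ in $R_z$. By Fact~\ref{models}$(ii)$, it equals $\xi(v,w)$ for any two of its non-collinear points $v,w$. The line $zx$ gives a point of $R_z$ outside this quadric. By Fact~\ref{models}$(iii)$, $x^\perp$ therefore contains a generator $G$ of $\Sigma$.

Suppose that $T_x\cap W\neq G$. Then $T_x$ contains a subspace of $W$ having $G$ as a hyperplane. Such a subspace contains a second generator of $\Sigma$, so $x$ is collinear to two non-collinear points of $\Sigma$. Lemma~\ref{symp} then gives $x\in\Sigma$, a contradiction. Hence $T_x\cap W=G$.
\end{proof}

\begin{theorem}\label{isMM}
The pair $(X,\Xi)$ is a Mazzocca--Melone set of split type $d=2a+2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{symp}, each member of $\Xi$ has dimension $d+1$ and meets $X$ in a hyperbolic quadric of dimension $d$.

(MM1) For non-collinear points, this holds by definition. If $x$ and $y$ are distinct and collinear, then Fact~\ref{models}, applied to $R_y$, provides a point $x'\in y^\perp\setminus x^\perp$. The subspace $W(x,x')$ contains both $x$ and $y$. Since $X$ spans $\PP^N$ and $N>d+1$, it also follows that $|\Xi|\geq2$.

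(MM2) Let $W_1,W_2\in\Xi$, and suppose that $p\in (W_1\cap W_2)\setminus X$. The points $x$ of the quadric $X\cap W_1$ whose tangent hyperplane in $W_1$ contains $p$ form a hyperplane section of that quadric. Each of them satisfies $p\in T_x\cap W_2$, and hence lies in $W_2$ by Lemma~\ref{ptsymp}. This hyperplane section contains two non-collinear points, so $W_1=W_2$ by Lemma~\ref{symp}.

(MM3) The tangent spaces in question lie in $T_x$, which has dimension $4a+2\leq2d$.
\end{proof}

\subsection{Conclusion}\label{concl}

\begin{proof}[Proof of Main Result~\ref{main}]
$(i)$ Suppose that $X$ is not the complete intersection of $c$ quadrics. Then $c\geq2$, and by Theorems~\ref{bound} and~\ref{residues}, we have $n=2c$ and $(a,N)\in\{(1,9),(2,15)\}$. By Theorem~\ref{isMM} and Fact~\ref{MM}, the point set of $X$ is projectively equivalent to that of $\Gr(2,5)$ in the first case, and to that of $\HS$ in the second. Both varieties are defined over the prime field, so the equivalence may be taken to be linear. As $X$ is reduced, it is then an equivalence of varieties.

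$(ii)$ Let $\Lambda$ be a general subspace of codimension $\sigma+1$, and put $X':=X\cap\Lambda$. Then $\Lambda$ misses the locus where $X$ is not lci, so $X'$ is lci. Its dimension is $n-\sigma-1\geq2c+1$. By Bertini's theorems for general linear sections, $X'$ is irreducible and generically reduced, and hence a variety, and it spans $\Lambda$. It is quadratic, of codimension $c$ in $\Lambda$. Part $(i)$ gives $\deg X=\deg X'=2^c$, and we conclude by Lemma~\ref{degree}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg}]
If $N+1\leq3c+1$, then the hypothesis applies to the homogeneous maximal ideal, and the assertion follows from Nakayama's lemma. Otherwise, $\mathfrak{p}$ defines a quadratic variety $X$ spanning $\PP^N$. The locus where $X$ is not lci has codimension at least $3c+2$ in $\PP^N$, that is, $\sigma\leq n-2c-2$. By Main Result~\ref{main}$(ii)$, $X$ is the complete intersection of $c$ quadrics. These generate a saturated ideal, which is therefore equal to $\mathfrak{p}$.
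\end{proof}

\end{document}
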